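\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\rmi}{{\rm i}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fD}{\mathfrak{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
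\newtheorem{rem}[theorem]{Remark}

\title[Hahn expansions and Efimov's law]{Hahn expansions with imaginary exponents, a Fredholm theorem and Efimov's geometric law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider holomorphic functions on a sector whose expansion at the vertex begins with imaginary powers of the variable and powers of its logarithm, and we prove a Fredholm theorem for this class. Poles may accumulate at the vertex, and the theorem locates them. We apply it to three-body Schr\"odinger operators in $\R^3$ with pair potentials of order $|x|^{-2-\delta}$ at infinity. For equal masses and resonant pairs the eigenvalues satisfy $E_n=-Ce^{-2\pi n/s_0}(1+O(e^{-\delta n}))$, where $s_0$ does not depend on the potentials. This is the geometric law predicted by Efimov in 1970. For arbitrary masses we obtain the law in each angular momentum with infinitely many bound states if the potentials are radial, and a secular equation for the small eigenvalues without any symmetry.
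\end{abstract}

\maketitle

\section{Introduction}

Sequences of eigenvalues with
\begin{equation}\label{law}
E_n\sim -C\,e^{-2\pi n/s_0},\qquad n\to\infty,
\end{equation}
are familiar from strongly attractive inverse square potentials. Efimov \cite{Ef1,Ef2} predicted that they also occur for three particles in $\R^3$ with short range forces, provided the pairs have no bound states but a resonance at zero energy. The constant $C$ should depend on the forces, while $s_0$ should not. For three identical bosons $s_0=1.0062\ldots$ is the positive root of
\begin{equation}\label{efimov}
s\cosh\frac{\pi s}{2}=\frac{8}{\sqrt3}\sinh\frac{\pi s}{6},
\end{equation}
so that $E_n/E_{n+1}$ should tend to $e^{2\pi/s_0}\approx 515$. This prediction is the basis of a large body of work in nuclear and cold atom physics (see e.g.\ \cite{NE}).

That there are infinitely many eigenvalues was proved by Yafaev \cite{Ya}, and by variational methods in \cite{OS,Ta1}. Sobolev \cite{So} and Tamura \cite{Ta2} found the leading asymptotics of the counting function. Their result amounts to $\log|E_n|=-2\pi n/s_0+o(n)$ and does not determine the ratio of consecutive eigenvalues. The law \eqref{law} itself is known for models with interactions of zero range (see \cite{MF,AHW,FFT}). For potentials it has, to our knowledge, remained open; compare the discussion in \cite{FFT}.

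In this paper we prove \eqref{law}, with an exponentially small relative error. The potentials are locally square integrable and $O(|x|^{-2-\delta})$ at infinity. They need not be radial, smooth or of one sign, and nothing is assumed about zero energy states of the three-body operator. For unequal masses several exponents $s_j$ may be present. We show that the small eigenvalues always agree, up to a relative error $O(|E|^\delta)$, with those of a finite system of Bessel operators of orders $\rmi s_j$. In particular the remainder $o(|\log|E||)$ in the formula of Sobolev and Tamura is bounded.

The presentation in sections \ref{sec:hahn} and \ref{sec:fred} is patterned on the theory of Hahn meromorphic functions of M\"uller and Strohmaier \cite{MS}. At a branch point which no change of variables can resolve, they adjoin to the coefficient ring the monomials that occur in the Bessel functions of a cone. A Fredholm problem is then reduced to a finite determinant over this ring, and the leading term of the determinant governs its zeros. In \cite{MS} the exponents are real, the leading term is one monomial, and so zeros cannot accumulate. Our argument ends in a similar determinant with imaginary exponents, which the hypotheses of \cite{MS} exclude. Several monomials can now have the same size, and the leading term has zeros of its own. For Efimov's problem it is a combination of $\kappa^{\rmi s_0}$ and $\kappa^{-\rmi s_0}$, where $E=-\kappa^2$, and this gives \eqref{law}. Only the non-decaying part of the expansion is needed, so we collect the other terms in a remainder.

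Several other ingredients are borrowed. The hyperspherical picture and the equations for the exponents go back to Efimov (see also \cite{NFJG}). The description of a resonant interaction by a weighted Dirichlet form is from \cite{AHS}. The analysis at zero energy follows the theory of elliptic operators on cylindrical ends (\cite{LM,Me}), and the finite dimensional reduction is a Grushin problem (\cite{SZ}).

Section \ref{sec:hahn} introduces the class of functions and describes their zeros, and section \ref{sec:fred} contains the Fredholm theorem. The basic example, Bessel operators of imaginary order, is the subject of section \ref{sec:bessel}. Section \ref{sec:app} treats the three-body problem. Its main results are Theorem \ref{main} and Corollary \ref{cor}.

\section{Hahn expansions with imaginary exponents}\label{sec:hahn}

Let $\Sigma_r=\{\kappa\in\C\mid 0<|\kappa|<r,\ |\arg\kappa|<\pi/8\}$, and let $\mathcal P$ be the ring of finite linear combinations of the monomials
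\[
\kappa^{\rmi\tau}(-\log\kappa)^n,\qquad (\tau,n)\in\R\times\N_0 .
\]
In the variable $w=-\log\kappa$ a non-zero $\ff\in\mathcal P$ is an entire function $\sum_{n=0}^N p_n(w)w^n$, where the $p_n$ are exponential sums with real frequencies and $p_N\ne0$. We call $p_N$ the \emph{leading coefficient}.

\begin{definition}
A holomorphic function $f$ on some $\Sigma_r$ has a \emph{Hahn expansion with principal part} $\ff\in\mathcal P$ if $f=\ff+O(|\kappa|^\delta)$ as $\kappa\to0$, for some $\delta>0$. The set of germs of such functions is denoted by $\mathcal A$.
\end{definition}

\begin{lemma}\label{lower}
Let $0\neq\ff\in\mathcal P$ and let $Z$ be its zero set in the $w$-plane. There are $c>0$ and $N_1\ge1$ such that, for all large real $x$, the disc $|w-x|\le1$ contains at most $N_1$ zeros, counted with multiplicity, and on this disc
\[
|\ff(w)|\ge c\,\min\{1,\dist(w,Z)\}^{N_1}.
\]
\end{lemma}
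\begin{proof}
Otherwise there are $x_j\to\infty$ at which the statement fails with $c=1/j$ and $N_1=j$. Along a subsequence $x_j^{-N}\ff(x_j+\cdot)$ converges locally uniformly to an exponential sum whose coefficients have the same moduli as those of $p_N$. This limit is not zero. Choose a circle about $0$, of radius between $1$ and $2$, on which it does not vanish. By Hurwitz's theorem the number of zeros of $\ff(x_j+\cdot)$ inside the circle is eventually constant. After division by the monic polynomial with these zeros, the functions converge on the closed disc to a function without zeros. This contradicts the choice of $x_j$.
\end{proof}

In particular no non-zero element of $\mathcal P$ is $O(|\kappa|^\delta)$, so the principal part is unique. Since elements of $\mathcal P$ grow at most like powers of $|\log\kappa|$, the set $\mathcal A$ is a ring and $f\mapsto\ff$ is a ring homomorphism.

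\begin{definition}
Two sets of positive numbers with multiplicities are \emph{asymptotically equal} if both avoid a neighbourhood of $0$, or if the following holds. After the elements above a suitable bound are removed from each, they can be listed as non-increasing sequences $\kappa_n,\kappa_n'\to0$ with $\kappa_n=\kappa_n'(1+O(\kappa_n^\delta))$ for some $\delta>0$.
\end{definition}

\begin{proposition}\label{zeros}
Let $f\in\mathcal A$ have principal part $\ff\ne0$, and suppose that the zeros of $f$ and $\ff$ in $\Sigma_r$ are real. Then the two zero sets are asymptotically equal.
\end{proposition}
\begin{proof}
We have $|f-\ff|\le Ce^{-\delta\Re w}$ on a half-strip. Put $\delta'=\delta/(2N_1)$, and let $\Omega$ be the union of the discs of radius $2e^{-\delta'w_i}$ about the real zeros $w_i$ of $\ff$. For large $\Re w$ and $w\notin\Omega$, $|\Im w|\le\pi/16$, Lemma \ref{lower} gives
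\[
|\ff(w)|\ge ce^{-\delta\Re w/2}>|f(w)-\ff(w)|.
\]
So all zeros of $f$ that are far enough to the right lie in $\Omega$. By the same lemma a component of $\Omega$ near a large real number $x$ consists of at most $N_1$ discs and has diameter $O(e^{-\delta'x})$. By Rouch\'e's theorem it contains equally many zeros of $f$ and of $\ff$.
\end{proof}

\begin{example}
If the leading coefficient is a single exponential, there are no zeros near $0$, as in \cite{MS}. If $\ff=\kappa^{\rmi s}-e^{\rmi\vartheta}\kappa^{-\rmi s}$ with $s>0$ and $\vartheta\in\R$, the zeros of $\ff$ form a geometric sequence with ratio $e^{-\pi/s}$.
\end{example}

\section{A Fredholm theorem for imaginary exponents}\label{sec:fred}

In our application only finitely many components of the solutions can be expanded. We therefore state the hypotheses in terms of these components.

\begin{theorem}\label{fredholm}
Let $F(\kappa):\mathcal B_1\to\mathcal B_2$, $\kappa\in\Sigma_r$, be a holomorphic family of Fredholm operators of index zero between Banach spaces. Let $\iota:\C^k\to\mathcal B_2$ be linear, let $\alpha_\kappa:\mathcal B_1\to\C^k$ be a holomorphic family of bounded linear maps, and let $\fD$ be a $k\times k$ matrix over $\mathcal P$. Suppose there are $C,\delta>0$ such that all solutions of $F(\kappa)u=\iota\beta$ satisfy
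\begin{equation}\label{hyp}
\alpha_\kappa u=0\ \Rightarrow\ u=0,\qquad
|\beta-\fD(\kappa)\alpha_\kappa u|\le C|\kappa|^\delta|\alpha_\kappa u| .
\end{equation}
Then there is a matrix $D$ over $\mathcal A$ with principal part $\fD$ and $\dim\ker D(\kappa)=\dim\ker F(\kappa)$.

Suppose in addition that $\det\fD\ne0$. Then $F^{-1}$ is meromorphic. If the poles of $F^{-1}$ and of $\fD^{-1}$ in $\Sigma_r$ are real and simple, then these two sets of poles, with multiplicities $\dim\ker F(\kappa)$ and $\dim\ker\fD(\kappa)$, are asymptotically equal.
\end{theorem}
\begin{proof}
The map $(u,\beta)\mapsto(F(\kappa)u-\iota\beta,\alpha_\kappa u)$ is Fredholm of index zero, and it is injective by \eqref{hyp}. Hence it has a holomorphic inverse. Let $D(\kappa)\alpha$ be the component $\beta$ of the preimage of $(0,\alpha)$. Then $D=\fD+O(|\kappa|^\delta)$, and $\alpha_\kappa$ maps $\ker F(\kappa)$ isomorphically onto $\ker D(\kappa)$.

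It follows that $\det D\in\mathcal A$ has principal part $\det\fD$. If this is not zero, $F$ is invertible somewhere, and $F^{-1}$ is meromorphic by the analytic Fredholm theorem. Moreover $D^{-1}=\alpha_\kappa F^{-1}\iota$. If the inverse of a holomorphic matrix has a simple pole, the Smith normal form shows that the order of the zero of the determinant is the dimension of the kernel. So the last assertion is Proposition \ref{zeros} for $\det D$.
\end{proof}

We allow $k=0$. Then \eqref{hyp} says that $F(\kappa)$ is injective, and there are no poles.

\section{Bessel operators of imaginary order}\label{sec:bessel}

Let $s=\diag(s_1,\dots,s_k)$ with $s_j\ge0$, and consider
\[
B=-\partial_\rho^2-\frac{s^2+\frac14}{\rho^2}\quad\text{on}\quad C_c^\infty((0,\infty),\C^k)\subset L^2((0,\infty),\C^k).
\]
With $\rho=e^t$, the function $\rho^{1/2}h(t)$ is annihilated by $B+\kappa^2$ if and only if $\cL_\kappa h=0$, where
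\[
\cL_\kappa=-\partial_t^2-s^2+\kappa^2e^{2t}.
\]
The solutions that decay as $t\to\infty$ are $\cK_\kappa\alpha=(\alpha_jK_{\rmi s_j}(\kappa e^t))_j$, $\alpha\in\C^k$. The Macdonald function has a convergent expansion in generalized powers (\cite[\S\S10.25, 10.27, 10.31]{DLMF}), with principal part
\[
K^0_{\rmi s_j}(x)=\begin{cases}\frac12\Gamma(\rmi s_j)(x/2)^{-\rmi s_j}+\frac12\Gamma(-\rmi s_j)(x/2)^{\rmi s_j},&s_j>0,\\ -\log(x/2)+\Gamma'(1),&s_j=0.\end{cases}
\]
The remainder and its image under $x\partial_x$ are $O(|x^2\log x|)$ as $x\to0$.

Let $\cS$ be the $2k$-dimensional space of solutions of $\cL_0p=0$, with a fixed norm. It carries the non-degenerate skew-Hermitian form $[p,\tilde p]=p'\cdot\overline{\tilde p}-p\cdot\overline{\tilde p'}$. We define $p_\kappa\alpha=(\alpha_jK^0_{\rmi s_j}(\kappa e^t))_j\in\cS$.

A subspace $\Lambda\subset\cS$ is \emph{Lagrangian} if it equals its orthogonal complement for this form. The operator $B$ has deficiency indices $(k,k)$. Its self-adjoint extensions $B_\Lambda$ are obtained by requiring that the leading term at $\rho=0$ be $\rho^{1/2}p(\log\rho)$ with $p$ in a Lagrangian subspace $\Lambda$ (see e.g.\ \cite{DR} for the scalar operators). Their essential spectrum is $[0,\infty)$ if $k\ge1$.

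\begin{lemma}\label{model}
Let $b:\cS\to\C^k$ be linear with Lagrangian kernel $\Lambda$, and put $\fD(\kappa)=b\circ p_\kappa$. Then $\fD$ is a matrix over $\mathcal P$ with $\det\fD\neq0$. The poles of $\fD^{-1}$ in $\Sigma_r$ are real and simple, and $\dim\ker\fD(\kappa)=\dim\ker(B_\Lambda+\kappa^2)$.
\end{lemma}
\begin{proof}
That the entries lie in $\mathcal P$, and the statement on kernels, are immediate from the definitions. Integration of the differential equation gives
\[
[p_\kappa\alpha,p_\kappa\alpha]=-2\rmi\,\Im(\kappa^2)\int_\R e^{2t}|\cK_\kappa\alpha|^2\,dt .
\]
Since the form vanishes on $\Lambda$, we also have $|[p,p]|\le C|p|\,|b(p)|$. Hence $|\fD(\kappa)\alpha|\ge c\,|\Im\kappa|\,|\alpha|$ locally uniformly in $\Sigma_r$, which proves the rest.
\end{proof}

\begin{example}\label{secular}
Suppose all $s_j>0$ and write $p_j=s_j^{-1/2}(z_j^+e^{\rmi s_jt}+z_j^-e^{-\rmi s_jt})$. Then $[p,p]=2\rmi(|z^+|^2-|z^-|^2)$, so $\Lambda$ is the graph of a unitary map. The negative eigenvalues $-\kappa^2$ of $B_\Lambda$ are thus given by
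\begin{equation}\label{det}
\det\big(1-\mathsf S\,\diag(\kappa^{2\rmi s_1},\dots,\kappa^{2\rmi s_k})\big)=0
\end{equation}
with a constant unitary matrix $\mathsf S$. For $k=1$ they are the simple eigenvalues $-Ce^{-2\pi n/s_1}$, $n\in\mathbb Z$. For $k=1$ and $s_1=0$ the function $\fD$ is affine in $\log\kappa$, and there is at most one negative eigenvalue.
\end{example}

Any $B_\Lambda$ differs from a direct sum of scalar extensions by a finite rank perturbation of the resolvent. Therefore, as $E\uparrow0$,
\begin{equation}\label{count}
\#\{\text{eigenvalues of $B_\Lambda$ in }(-1,E)\}=\frac{s_1+\dots+s_k}{2\pi}\,\big|\log|E|\big|+O(1).
\end{equation}

We also need the inhomogeneous equation.

\begin{lemma}\label{inhom}
Let $\kappa\in\Sigma_{1/e}$, $L=-\log|\kappa|$ and $0\le t_0\le L$. Suppose that $h\in H^1(t_0,\infty)$ solves $\cL_\kappa h=r_1'-r_0$ with $r_0,r_1\in L^2(t_0,\infty)$. Then there is $\alpha\in\C^k$ with
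\[
\|h-\cK_\kappa\alpha\|_{H^1(t_0,\infty)}\le CL^3(\|r_0\|+\|r_1\|),
\]
where $C$ depends only on $s$.
\end{lemma}
\begin{proof}
Put $t_1=L+C_1$. If $C_1$ is large, the form of $\cL_\kappa$ is coercive, uniformly in $\kappa$, on the space of $h_1\in H_0^1(t_1,\infty)$ with $\kappa e^th_1\in L^2$. The Lax--Milgram lemma gives a solution $h_1$ on $(t_1,\infty)$ with norm at most $C(\|r_0\|+\|r_1\|)$. Since
\[
(h_1'+r_1)'=(\kappa^2e^{2t}-s^2)h_1+r_0,
\]
the value of $h_1'+r_1$ at $t_1$ obeys the same bound. Continue $h_1$ to $[t_0,t_1]$ by means of the first order system for $(h_1,h_1'+r_1)$. By the Bessel expansions, the fundamental matrix normalized at $t_1$ and its inverse are $O(L)$ on this interval. Variation of constants gives the stated bound for $h_1$. Finally $h-h_1$ is a square integrable solution of the homogeneous equation.
\end{proof}

\section{Applications: the eigenvalues of three-body operators}\label{sec:app}

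\subsection{The pair interactions}
Let $m_1,m_2,m_3>0$, and let $X\cong\R^6$ be the space of $(\mathbf r_1,\mathbf r_2,\mathbf r_3)\in(\R^3)^3$ with $\sum m_a\mathbf r_a=0$, with norm $\rho=(2\sum m_a|\mathbf r_a|^2)^{1/2}$. If $(a,b,c)$ is a cyclic permutation of $(1,2,3)$, we label the pair $\{b,c\}$ by $a$. The Jacobi coordinates
\[
x_a=\Big(\frac{2m_bm_c}{m_b+m_c}\Big)^{1/2}(\mathbf r_b-\mathbf r_c),\qquad
y_a=\Big(\frac{2m_a(m_1+m_2+m_3)}{m_b+m_c}\Big)^{1/2}\mathbf r_a
\]
are orthonormal coordinates on $X$. For distinct $a,b,c$ one has
\begin{equation}\label{angles}
y_b=-\sin\vartheta_{ab}\;y_a\quad\text{on }\{x_a=0\},\qquad
\sin^2\vartheta_{ab}=\frac{m_am_b}{(m_a+m_c)(m_b+m_c)},
\end{equation}
with $0<\vartheta_{ab}<\pi/2$. The Hamiltonian in the centre of mass frame is
\[
H=-\Delta+V,\qquad V=\sum_a v_a(x_a).
\]
Our assumptions are:
\begin{enumerate}[(V1)]
\item $v_a\in L^2_{\rm loc}(\R^3)$ is real, and $v_a(x)=O(|x|^{-2-\delta_0})$ at infinity for some $\delta_0\in(0,\frac12)$.
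\item $-\Delta+v_a\ge0$ on $L^2(\R^3)$.
\end{enumerate}
Then $H$ is self-adjoint on $H^2(X)$, and its essential spectrum is $[0,\infty)$ by the HVZ theorem (\cite[Theorem XIII.17]{RS}). The pair $a$ is called \emph{resonant} if $(-\Delta+v_a)\varphi=0$ has a non-zero solution that tends to zero at infinity. We put $d_a=1$ in this case and $d_a=0$ otherwise. The following fact is well known.

\begin{lemma}\label{twobody}
The equation $(-\Delta+v_a)\varphi_a=0$ has a unique solution $\varphi_a\in H^2_{\rm loc}(\R^3)$ with
\[
\varphi_a=|x|^{-d_a}+O(|x|^{-d_a-\delta_0}),\qquad \nabla\varphi_a=\nabla|x|^{-d_a}+O(|x|^{-1-d_a-\delta_0})
\]
at infinity. It is continuous and strictly positive.
\end{lemma}
\begin{proof}
We drop the index. Let $G_0$ be convolution with $(4\pi|x|)^{-1}$, and let $g\in L^2_{\rm loc}$ be $O(|x|^{-2-p})$. Then $G_0g=O(|x|^{-p})$ if $0<p<1$, and $G_0g=c_1|x|^{-1}+O(|x|^{-p})$ if $1<p<2$. These estimates may be differentiated once. The operator $G_0v$ is compact from bounded continuous functions to $C_0(\R^3)$.

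By iteration, a bounded solution of $\varphi=-\lambda G_0v\varphi$ equals $c_1|x|^{-1}+O(|x|^{-1-\delta_0})$. It then satisfies $\int(|\nabla\varphi|^2+\lambda v|\varphi|^2)=0$, so by (V2) it vanishes if $0\le\lambda<1$. For these $\lambda$ the equation $\varphi^\lambda=1-\lambda G_0v\varphi^\lambda$ therefore has a unique bounded solution. It is positive, by continuity in $\lambda$ and Harnack's inequality (\cite[\S C.1]{Si}). As $\lambda\uparrow1$, a subsequence of $\varphi^\lambda/\|\varphi^\lambda\|_\infty$ converges uniformly to a solution $\varphi>0$ of $\varphi=c_2-G_0v\varphi$ with $c_2\ge0$.

If $c_2>0$, then $\varphi/c_2$ has the stated asymptotics with $d=0$. If $c_2=0$, then $\varphi/c_1$ has them with $d=1$, provided $c_1\ne0$. To see that $c_1\neq 0$, let $y(r)>0$ be $r$ times the spherical mean of $\varphi$. Then $|y''|\le Cr^{-2-\delta_0}y$ for large $r$. If $c_1=0$, two integrations from infinity give $\sup_{[r,\infty)}y\le Cr^{-\delta_0}\sup_{[r,\infty)}y$, which is impossible.

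The quotient of any solution by $\varphi$ satisfies the maximum principle. This gives uniqueness, and it shows that the pair is not resonant if $c_2>0$.
\end{proof}

\subsection{The three-body operator as a form on a cylinder}
Let $S$ be the unit sphere of $X$, with volume element $d\omega$, and put $t=\log\rho$. Define $\theta_a\in[0,\pi/2]$ by $|x_a|=\rho\sin\theta_a$, and let $\theta=\min_a\theta_a$. The sets $C_a=\{\theta_a=0\}\subset S$ are disjoint two-spheres. In terms of the directions $\hat x_a,\hat y_a\in S^2$ the metric of $S$ is
\[
d\theta_a^2+\sin^2\theta_a\,d\hat x_a^2+\cos^2\theta_a\,d\hat y_a^2 .
\]
Fix $\theta_0<\pi/6$ such that the tubes $\{\theta_a\le3\theta_0\}$ are disjoint. Let $\chi_a=\chi(\theta_a)$, where $\chi$ is smooth with values in $[0,1]$, equal to $1$ on $[0,2\theta_0]$ and to $0$ beyond $3\theta_0$. We introduce the positive functions
\begin{align*}
\Psi&=\sum_a\chi_a\,\varphi_a(x_a)|y_a|^{d_a-2}+\Big(1-\sum_a\chi_a\Big)\rho^{-2}=:\rho^{-2}J_t(\omega),\\
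J_\infty&=\sum_a\chi_a(\sin\theta_a)^{-d_a}(\cos\theta_a)^{d_a-2}+1-\sum_a\chi_a .
\end{align*}
Put $W_t=\rho^2(H\Psi)/\Psi$ and, away from the $C_a$, $W_\infty=J_\infty^{-1}(-\Delta_S+4)J_\infty$. Where $\chi_a=1$, the potential $v_a$ cancels and
\[
(H\Psi)/\Psi=\sum_{b\ne a}v_b(x_b)-2(1-d_a)|y_a|^{-2}.
\]
Elsewhere all $|x_b|$ are comparable to $\rho$. Hence $W_\infty$ is bounded, and Lemma \ref{twobody} gives, for $t\ge T$ with $T$ large,
\begin{gather}
|W_t-W_\infty|\le Ce^{-\delta_0t},\qquad |J_t/J_\infty-1|\le C(e^t\theta)^{-\delta_0}\ \text{ where }\theta\ge e^{-t},\label{J1}\\
J_t\asymp\prod_a(\theta_a+e^{-t})^{-d_a}\le CJ_\infty,\qquad \|\partial_tJ_t\|_{L^2(S)}\le Ce^{-\delta_0t}.\label{J2}
\end{gather}
For the last bound note that $d_a\varphi_a+x\cdot\nabla\varphi_a$ is locally square integrable and $O(|x|^{-d_a-\delta_0})$. The tube about $C_a$ thus contributes at most $C\rho^{2d_a-3}(1+\int_1^\rho r^{2-2d_a-2\delta_0}dr)$ to $\|\partial_tJ_t\|^2$.

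For $T\le t\le\infty$ let $d\mu_t=J_t^2d\omega$. We write $\langle\cdot,\cdot\rangle_t$ and $\|\cdot\|_t$ for the inner product and norm of $L^2(\mu_t)$. Let $H^1(\mu_t)$ be the space of $f\in H^1(S)$ for which $\|f\|_{1,t}^2=\|\nabla f\|_t^2+\|f\|_t^2$ is finite, and set
\[
\fa_t(f,\tilde f)=\langle\nabla f,\nabla\tilde f\rangle_t+\langle W_tf,\tilde f\rangle_t .
\]
As $\nabla\varphi_a\in L^6_{\rm loc}(\R^3)$, multiplication by $\Psi^{\pm1}$ preserves $H^1_{\rm loc}(X\setminus\{0\})$. For $u=\Psi f$ and $\tilde u=\Psi\tilde f$ in this space put
\[
q_t(u,\tilde u)=\langle\partial_tf,\partial_t\tilde f\rangle_t+\fa_t(f,\tilde f),\qquad |u|_t^2=\|\partial_tf\|_t^2+\|f\|_{1,t}^2,\qquad [u]_I^2=\int_I|u|_t^2\,dt.
\]
If $\tilde u$ has compact support in $\{t\ge T\}$, integration by parts yields
\begin{equation}\label{form}
Q(u,\tilde u):=\int_X(\nabla u\cdot\nabla\overline{\tilde u}+Vu\overline{\tilde u})=\int q_t(u,\tilde u)\,dt,\qquad
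\int_Xu\overline{\tilde u}=\int e^{2t}\langle f,\tilde f\rangle_t\,dt .
\end{equation}

\subsection{The operator on the cross-section}

\begin{lemma}\label{tube}
Let $T\le t\le\infty$, let $\eta>0$ with $e^{-t}\le\eta\le\theta_0$, and let $f\in H^1(\mu_t)$. With constants independent of $t$ and $\eta$:
\begin{enumerate}[a)]
\item $\int_{\theta<\eta}|f|^2d\mu_t\le C\eta\|f\|_{1,t}^2$.
\item There is $f^\eta\in H^1(\mu_\infty)$, equal to $f$ on $\{\theta\ge\eta\}$, whose $H^1(\mu_\infty)$-norm over $\{\theta<\eta\}$ is at most $C$ times the $H^1(\mu_t)$-norm of $f$ over $\{\eta<\theta<2\eta\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in one tube. If $d_a=0$, part a) follows from Hardy's inequality in $x_a$. If $d_a=1$, then $\mu_t$ is comparable to $d\theta\,d\hat x\,d\hat y$ for $e^{-t}<\theta<2\theta_0$. In this range the Sobolev inequality in the variable $\theta$ gives $\int|f|^2d\hat x\,d\hat y\le C\|f\|_{1,t}^2$. On $\{\theta<2e^{-t}\}$ the density $J_t^2$ is comparable to a constant. So Poincar\'e's inequality in $x_a$ bounds the integral over $\{\theta<e^{-t}\}$ by $C$ times that over $\{e^{-t}<\theta<2e^{-t}\}$, plus $Ce^{-2t}\|\nabla f\|_t^2$.

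For b) let $f_0$ be the mean of $f$ over $\hat x$, and define for $\theta<\eta$
\[
f^\eta(\theta,\hat x,\hat y)=f_0(2\eta-\theta,\hat y)+\frac\theta\eta\,(f-f_0)(2\eta-\theta,\hat x,\hat y).
\]
The density of $\mu_\infty$ with respect to $d\theta\,d\hat x\,d\hat y$ at $\theta$ is at most $C$ times that of $\mu_t$ at $2\eta-\theta$. The bound follows by differentiation. The term $\eta^{-1}(f-f_0)$ is controlled by Poincar\'e's inequality on $S^2$.
\end{proof}

By part a) and Rellich's theorem, $H^1(\mu_\infty)$ embeds compactly into $L^2(\mu_\infty)$. So the closed form $\fa_\infty$ defines a self-adjoint operator $A$ with discrete spectrum. It commutes with simultaneous rotations of the three particles, and it depends only on the masses and on the set of resonant pairs. The proof of the next proposition is a computation, which we postpone to the end of this subsection.

\begin{proposition}\label{cross}
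The eigenfunctions of $A$ with non-positive eigenvalue are Lipschitz continuous. There are none unless at least two pairs are resonant. In that case the following holds.
\begin{enumerate}[a)]
\item In angular momentum $\ell$ there is at most one non-positive eigenvalue $-(s^{(\ell)})^2$, and it has multiplicity $2\ell+1$.
\item For $\ell=0$ it exists and is negative. The number $s_0=s^{(0)}$ is the unique $s>0$ for which $s\cosh(\pi s/2)$ is an eigenvalue of the matrix, indexed by the resonant pairs, with zero diagonal and entries $\sinh(s\vartheta_{ab})/(\sin\vartheta_{ab}\cos\vartheta_{ab})$.
\item For equal masses there is no non-positive eigenvalue with $\ell\ge1$.
\end{enumerate}
\end{proposition}

To include symmetries, let $G$ be a compact group generated by simultaneous orthogonal transformations of the $\mathbf r_a$ and by permutations of particles of equal mass. Suppose that it permutes the functions $v_a(x_a)$ as it permutes the pairs. A \emph{symmetry class} is the range of an orthogonal projection obtained by integrating the action of $G$ against a measure. Examples are the whole space, the bosonic functions, and, for radial potentials, the functions with given angular momentum quantum numbers. By uniqueness in Lemma \ref{twobody} the function $\Psi$ is $G$-invariant, and so are all the forms above.

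We fix a symmetry class and take all functions in it. Let $-s_1^2,\dots,-s_k^2$, $s_j\ge0$, be the non-positive eigenvalues of $A$ in this class, with orthonormal eigenfunctions $\Phi_j$. By \eqref{J1} and \eqref{J2} their Gram matrix in $L^2(\mu_t)$ tends to the identity and has derivative $O(e^{-\delta_0t})$. Applying its inverse square root we obtain an orthonormal system $e_j(t)$ in $L^2(\mu_t)$, such that $e_j-\Phi_j$ and $\partial_te_j$ are $O(e^{-\delta_0t})$ in Lipschitz norm. For $u=\Psi f$ and for $\C^k$-valued $h(t)$ put
\[
(Pu)_j(t)=\langle f,e_j\rangle_t,\qquad P^*h=\Psi\sum_jh_je_j .
\]
Then $PP^*h=h$.

\begin{lemma}\label{channels}
Let $\delta_1=\delta_0/2$. If $T$ is large, there are $C,c_0>0$ such that for $t\ge T$:
\begin{enumerate}[a)]
\item $|Pu|+|(Pu)'|\le C|u|_t$ and $|P^*h|_t\le C(|h|+|h'|)$.
\item For each $u$ there are $r_0,r_1$ with $|r_0|+|r_1|\le Ce^{-\delta_1t}|u|_t$, such that for all $h$
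\[
q_t(u,P^*h)=\big((Pu)'+r_1\big)\cdot\overline{h'}+\big(r_0-s^2Pu\big)\cdot\overline h .
\]
\item $q_t(u,u)\ge c_0|u|_t^2$ if $Pu(t)=0$, and $q_t(u,u)\ge-C|Pu(t)|^2$ in general.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $e_j$ is bounded, \eqref{J2} gives $(Pu)_j'=\langle\partial_tf,e_j\rangle_t+O(e^{-\delta_0t}\|f\|_t)$. This and the bounds on $e_j$ prove a), and they reduce b) to
\begin{equation}\label{quasi}
|\fa_t(f,\Phi_j)+s_j^2\langle f,\Phi_j\rangle_t|\le Ce^{-\delta_1t}\|f\|_{1,t}.
\end{equation}
Take $\eta=e^{-t/2}$ and subtract $\fa_\infty(f^\eta,\Phi_j)+s_j^2\langle f^\eta,\Phi_j\rangle_\infty=0$. By \eqref{J1} the contributions of $\{\theta\ge\eta\}$ differ by $O(e^{-\delta_1t}\|f\|_{1,t})$. Those of $\{\theta<\eta\}$ are $O(\eta^{1/2}\|f\|_{1,t})$, because $\Phi_j$ is Lipschitz and this set has measure $O(\eta)$ for both $\mu_t$ and $\mu_\infty$. This proves \eqref{quasi}.

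For c) let $\|f\|_{1,t}=1$ and $\langle f,\Phi_j\rangle_t=0$ for all $j$. Among the dyadic $\eta\in[e^{-t/2},e^{-t/4}]$ choose one for which $\{\eta<\theta<2\eta\}$ contributes at most $C/t$ to $\|f\|_{1,t}^2$. Lemma \ref{tube} and \eqref{J1} give, uniformly in $f$ as $t\to\infty$,
\[
\fa_\infty(f^\eta,f^\eta)\le\fa_t(f,f)+o(1),\quad \|f^\eta\|_\infty^2=\|f\|_t^2+o(1),\quad \langle f^\eta,\Phi_j\rangle_\infty=o(1),
\]
where $\|\cdot\|_\infty$ is the norm of $L^2(\mu_\infty)$. If $\lambda_+$ is the least positive eigenvalue of $A$, it follows that $\fa_t(f,f)\ge\lambda_+\|f\|_t^2-o(1)$. Also $\fa_t(f,f)\ge1-C\|f\|_t^2$. A convex combination of the two inequalities proves the first statement of c). The second follows on splitting off $\sum_j(Pu)_je_j$ from $f$ and applying the Cauchy--Schwarz inequality to the cross term of $\fa_t$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{cross}}]
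Let $A\Phi=\lambda\Phi$ with $\lambda\le0$. We may assume that $\Phi$ has angular momentum $\ell$. The function $U=J_\infty\Phi\in L^2(S)$ solves $(-\Delta_S+4-\lambda)U=0$ away from the $C_a$. On $S$ the left side is therefore a distribution in $H^{-2}$ supported on submanifolds of codimension three. Such a distribution contains no normal derivatives, so it equals $4\pi\sum_aY_a\delta_{C_a}$. By equivariance the $Y_a$ are spherical harmonics of degree $\ell$. If $d_a=0$, then $U\in H^1$ near $C_a$, which forces $Y_a=0$.

As $-\Delta_S+4-\lambda$ is invertible, separation of variables gives
\begin{equation}\label{faddeev}
U=\sum_{a\ {\rm resonant}}U_a,\qquad U_a=\frac{R(\theta_a)\,Y_a(\hat y_a)}{\sin\theta_a\cos\theta_a},
\end{equation}
where
\[
-R''+\frac{\ell(\ell+1)}{\cos^2\theta}R=\lambda R,\qquad R(0)=1,\quad R(\pi/2)=0 .
\]
The function $R$ is positive, convex and decreasing on $[0,\pi/2)$, and $U_a$ is smooth away from $C_a$.

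For any choice of the $Y_a$ the function $\Phi=U/J_\infty$ is Lipschitz, because near a resonant $C_a$ it equals
\[
R(\theta_a)Y_a+\sin\theta_a\cos\theta_a\sum_{b\ne a}U_b .
\]
There $d\mu_\infty=d\theta\,d\hat x\,d\hat y$. By integration by parts, $A\Phi=\lambda\Phi$ holds if and only if $\partial_{\theta_a}\Phi=0$ at $\theta_a=0$ for all resonant $a$. By \eqref{angles} this condition reads $M(\lambda)Y=0$, where
\[
M_{aa}=R'(0),\qquad M_{ab}=(-1)^\ell\,\frac{R(\pi/2-\vartheta_{ab})}{\sin\vartheta_{ab}\cos\vartheta_{ab}}\quad(a\ne b).
\]
Since $R'(0)<0$, a non-zero solution requires two resonant pairs.

Fix $Y$ and write $U^\lambda$ for \eqref{faddeev}. The function $U^\lambda-U^{\lambda'}=(\lambda-\lambda')(-\Delta_S+4-\lambda)^{-1}U^{\lambda'}$ restricts to $(M(\lambda)-M(\lambda'))Y$ on the resonant $C_a$. Pairing with $Y$ and letting $\lambda'\to\lambda$ we get $4\pi\langle M'(\lambda)Y,Y\rangle=\|U^\lambda\|^2_{L^2(S)}$. So $M$ is strictly increasing. It is negative definite for $\lambda\ll0$, since $R'(0)\le-|\lambda|^{1/2}$ and $0\le R\le1$. Hence the number of non-positive eigenvalues in angular momentum $\ell$ is $2\ell+1$ times the number of non-negative eigenvalues of $M(0)$.

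Write $M(0)=|R'(0)|(-1+(-1)^\ell\mathsf T)$, where $\mathsf T$ has zero diagonal and entries $\tau_\ell(\vartheta_{ab})>0$. For $\lambda=0$ and $z=\pi/2-\theta$, the function $R$ is a multiple of $z$ if $\ell=0$, and of $1-z\cot z$ if $\ell=1$. By the maximum principle $R/|R'(0)|$ decreases with $\ell$. Thus
\begin{equation}\label{tau}
\tau_0(\vartheta)=\frac{\vartheta}{\sin\vartheta\cos\vartheta}>1,\qquad
\tau_\ell(\vartheta)\le\tau_1(\vartheta)=\frac{2(1-\vartheta\cot\vartheta)}{\pi\sin\vartheta\cos\vartheta}\le\frac2\pi\tan\vartheta\quad(\ell\ge1).
\end{equation}
In particular $\tau_\ell(\vartheta)<\frac12$ if $\ell\ge1$ and $\vartheta\le\pi/6$.

For two resonant pairs $\mathsf T$ has eigenvalues $\pm\tau_\ell$, and a) follows. For three resonant pairs and $\ell=0$, it has zero trace and positive determinant, hence exactly one positive eigenvalue. For $\ell\ge1$ let $m_c$ be the largest mass. Then $\vartheta_{ab}\le\pi/6$, so $M(0)$ is negative definite on $\{Y_c=0\}$. This proves a).

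Part b) follows from $\tau_0>1$ and the formula $R=\sinh(sz)/\sinh(\pi s/2)$ for $\ell=0$, $\lambda=-s^2$. For equal masses all $\vartheta_{ab}$ equal $\pi/6$, so $\|\mathsf T\|<1$ if $\ell\ge1$. This proves c).
\end{proof}

\subsection{Solutions at zero energy}
Let $\zeta$ be smooth and non-decreasing, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$, and put $\zeta_\tau(t)=\zeta(t-\tau)$. Let $X_0=\{\rho<e^{T+1}\}$. For $\sigma\in\R$ let $\cV_\sigma$ be the Hilbert space of $u\in H^1_{\rm loc}(X)$ with finite norm
\[
\|u\|_{\cV_\sigma}^2=\|u\|_{H^1(X_0)}^2+\int_T^\infty e^{2\sigma t}|u|_t^2\,dt .
\]
Functions of compact support are dense in it. By \eqref{form}, $Q$ extends to a bounded form on $\cV_\sigma\times\cV_{-\sigma}$. Hence $H$ maps $\cV_\sigma$ to the antidual $\cW_\sigma$ of $\cV_{-\sigma}$. For $\tau\ge T$ we have
\begin{equation}\label{comm}
Q(u,\zeta_\tau\tilde u)-Q(\zeta_\tau u,\tilde u)=\int\zeta_\tau'\,\big(\langle\partial_tf,\tilde f\rangle_t-\langle f,\partial_t\tilde f\rangle_t\big)\,dt .
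\end{equation}
Fix $\gamma>0$ with $2\gamma\le\delta_1$ and $\gamma^2\le c_0/2$. Let $\cZ$ and $\cN$ be the kernels of $H$ in $\cV_{-\gamma}$ and $\cV_\gamma$ respectively.

\begin{proposition}\label{zero}
Let $\sigma=\pm\gamma$.
\begin{enumerate}[a)]
\item There is $T_1\ge T+1$ such that $\|u\|_{\cV_\sigma}\le C\|Hu\|_{\cW_\sigma}$ for all $u\in\cV_\sigma$ supported in $\{t\ge T_1\}$. The operator $H:\cV_\sigma\to\cW_\sigma$ is Fredholm. Its range is the annihilator of $\cZ$ for $\sigma=\gamma$, and of $\cN$ for $\sigma=-\gamma$.
\item A function $u\in\cV_{-\gamma}$ satisfies $Hu\in\cW_\gamma$ if and only if $u-P^*(\zeta_Tp)\in\cV_\gamma$ for some $p=p(u)\in\cS$, which is then unique.
\item The subspace $\Lambda=p(\cZ)$ of $\cS$ is Lagrangian.
\item For $u_0\in\cN$ and $\tau\ge T_1+1$,
\[
[u_0]_{(\tau,\infty)}+e^{\delta_1\tau}\|Pu_0\|_{H^1(\tau,\infty)}\le C[u_0]_{(\tau-1,\tau)} .
\]
\end{enumerate}
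\end{proposition}
\begin{proof}
We use two facts. First, let $H^{\pm1}_\sigma=e^{-\sigma t}H^{\pm1}(\R,\C^k)$. Then $\cL_0:H^1_\sigma\to H^{-1}_\sigma$ is an isomorphism, because $|(\xi+\rmi\sigma)^2-s_j^2|\ge c(1+\xi^2)$ for real $\xi$. Second, suppose that $g$ is supported in $\{t\ge T+1\}$ and $Pg=0$, and let $\phi(t)$ be real and Lipschitz with $|\phi'|\le\gamma$ and $e^\phi g\in\cV_0$. Then Lemma \ref{channels}c) gives
\begin{equation}\label{agmon}
\Re Q(g,e^{2\phi}g)=Q(e^\phi g,e^\phi g)-\int\phi'^2\|e^\phi g/\Psi\|_t^2\,dt\ge\frac{c_0}2\|e^\phi g\|_{\cV_0}^2 .
\end{equation}

a) Write $u=P^*h+g$ with $h=Pu$. Testing $Hu$ with $P^*(\zeta_T\tilde h)$ and using Lemma \ref{channels}b) we obtain
\[
\|h\|_{H^1_\sigma}\le C\|\cL_0h\|_{H^{-1}_\sigma}\le C\|Hu\|_{\cW_\sigma}+Ce^{-\delta_1T_1}\|u\|_{\cV_\sigma}.
\]
Next test with $e^{2\sigma t}g$. Since $P(e^{2\sigma t}g)=0$, only the remainder in Lemma \ref{channels}b) contributes to $Q(P^*h,e^{2\sigma t}g)$. So \eqref{agmon} gives the same bound for $\|g\|_{\cV_\sigma}$. For large $T_1$ the last term can be absorbed.

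Together with the interior elliptic estimate this yields, for all $u\in\cV_\sigma$,
\[
\|u\|_{\cV_\sigma}\le C\big(\|Hu\|_{\cW_\sigma}+\|u\|_{L^2(\rho<e^{T_1+2})}\big).
\]
By Rellich's theorem both operators have finite dimensional kernel and closed range. They are adjoint to each other, and a) follows.

b) The ``if'' part follows from Lemma \ref{channels}b), since $p$ grows at most linearly. Uniqueness holds because no non-zero element of $\cS$ decays. For the converse we may assume that $u=P^*h+g$ is supported in $\{t\ge T_1\}$. As $2\gamma\le\delta_1$, Lemma \ref{channels}b) gives $\cL_0h\in H^{-1}_\gamma$. Hence $h-p\in H^1_\gamma$ for some $p\in\cS$.

Now test with $e^{2\phi}g$, where $\phi=\gamma\min(t,2N-t)$. The same lemma and \eqref{agmon} give
\[
\|e^\phi g\|^2_{\cV_0}\le C_u\|e^{2\phi}g\|_{\cV_{-\gamma}}\le C_u'\|e^\phi g\|_{\cV_0},
\]
uniformly in $N$. Letting $N\to\infty$ we find $g\in\cV_\gamma$.

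c) Let $u,\tilde u$ be as in b). Replacing $\zeta_\tau$ by $1-\zeta_\tau$ in \eqref{comm} and letting $\tau\to\infty$ we get
\[
\langle Hu,\tilde u\rangle-\overline{\langle H\tilde u,u\rangle}=-[p(u),p(\tilde u)].
\]
So the form vanishes on $\Lambda$. If $[p,\Lambda]=0$, then $HP^*(\zeta_Tp)$ annihilates $\cZ$ and hence lies in $H\cV_\gamma$. This means $p\in\Lambda$.

d) By a), applied to $\zeta_{\tau-1}u_0$, and by \eqref{comm},
\[
\int_\tau^\infty e^{2\gamma(t-\tau)}|u_0|_t^2\,dt\le C[u_0]^2_{(\tau-1,\tau)} .
\]
On $(\tau,\infty)$ we have $\cL_0Pu_0=r_1'-r_0$, with $r_0,r_1$ from Lemma \ref{channels}b). Extend $r_0,r_1$ by zero to $t<\tau$ and solve this equation in $H^1_\gamma$. On $(\tau,\infty)$ the solution differs from $Pu_0$ by a decaying element of $\cS$, so it equals $Pu_0$. The estimate follows.
\end{proof}

By c), $\dim\cZ/\cN=k$. Choose $\xi_1,\dots,\xi_k\in C_c^\infty(X)$ which annihilate $\cN$ and form a basis of the antidual of $\cZ/\cN$, and put $\iota\beta=\sum_j\beta_j\xi_j$. By a), the equation $H\psi=\iota\beta$ is solvable in $\cV_{-\gamma}$ for every $\beta$. So
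\[
\cZ'=\{\psi\in\cV_{-\gamma}\mid H\psi\in\iota\C^k\}
\]
has dimension $\dim\cN+2k$. If $\psi\in\cZ'$ and $p(\psi)=0$, then $\psi\in\cV_\gamma$. In that case $H\psi$ annihilates $\cZ$, and so $\psi\in\cN$. Hence $p:\cZ'/\cN\to\cS$ is an isomorphism.

We choose a linear right inverse $p\mapsto\psi_p\in\cZ'$ and define $b:\cS\to\C^k$ by
\[
H\psi_p=\iota b(p).
\]
The kernel of $b$ is $\Lambda$.

\subsection{The eigenvalues near zero}
We apply Theorem \ref{fredholm} to $F(\kappa)=H+\kappa^2:H^2(X)\to L^2(X)$, with $\iota$ as above, $\fD(\kappa)=b\circ p_\kappa$, and
\[
(\alpha_\kappa u)_j=\frac{\kappa^2}{n_j}\int_T^\infty e^{2t}(Pu)_j(t)\,K_{\rmi s_j}(\kappa e^t)\,dt,\qquad n_j=\int_0^\infty xK_{\rmi s_j}(x)^2\,dx>0 .
\]
These functionals are holomorphic in $\kappa$, and $|\alpha_\kappa u|\le C|\kappa|\,\|u\|_{L^2(X)}$ by \eqref{form}.

\begin{proposition}\label{key}
Condition \eqref{hyp} holds on $\Sigma_r$ for some $r>0$.
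\end{proposition}
\begin{proof}
Let $u=\Psi f\in H^2(X)$ solve $(H+\kappa^2)u=\iota\beta$, and put
\begin{gather*}
\alpha=\alpha_\kappa u,\qquad \nu=|\kappa|\,\|u\|_{L^2(X)},\qquad L=-\log|\kappa|,\\
\varepsilon=\delta_1/4,\qquad t_0=(1-\varepsilon)L,\qquad I=(t_0,t_0+1),\qquad \eta=e^{-\gamma\varepsilon L}.
\end{gather*}
Each of $e^{-\varepsilon L}$, $e^{-\gamma t_0}$ and $e^{\varepsilon L-\delta_1t_0}$ is at most $\eta$. We take $L$ large. The sign $\preceq$ denotes an inequality up to a factor $CL^C$, with $C$ independent of $\kappa$ and $u$. Recall that $|\alpha|\le C\nu$.

\emph{Step 1: the region $t>t_0$.} Since $\Re\kappa^2>0$ and $W_t$ is bounded, Caccioppoli's inequality for \eqref{form} gives, for all sufficiently large $\tau$,
\begin{equation}\label{cacc}
[u]^2_{(\tau,\infty)}\le C\int_{\tau-1}^\infty\|f\|_t^2\,dt\le Ce^{2(L-\tau)}\nu^2 .
\end{equation}
In particular $u\in\cV_0$. Testing the equation with functions $P^*h$ shows that $\cL_\kappa Pu=r_1'-r_0$ on $(t_0,\infty)$. By Lemma \ref{channels}b) and \eqref{cacc}, the $r_i$ have $L^2$-norm at most $C\eta\nu$ there. Lemma \ref{inhom} provides $\alpha'$ with $\|Pu-\cK_\kappa\alpha'\|_{H^1(t_0,\infty)}\preceq\eta\nu$.

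Insert this into the definition of $\alpha$. The part of the integral with $t<t_0$ is $\preceq e^{-\varepsilon L}\nu$ by the Cauchy--Schwarz inequality. Moreover $\kappa^2\int_{t_0}^\infty e^{2t}K_{\rmi s_j}(\kappa e^t)^2dt$ differs from $n_j$ by $\preceq e^{-2\varepsilon L}$. Hence $|\alpha'-\alpha|\preceq\eta\nu$, and
\begin{equation}\label{outer}
\|Pu-\cK_\kappa\alpha\|_{H^1(t_0,\infty)}\preceq\eta\nu,\qquad \|Pu-p_\kappa\alpha\|_{H^1(I)}\preceq\eta\nu .
\end{equation}

\emph{Step 2: the region $t<L$.} Let $u_L=(1-\zeta_L)u$. By \eqref{form},
\[
\|\kappa^2u_L\|_{\cW_{-\gamma}}\le C|\kappa|^2e^{(1-\gamma)L}\|u\|_{L^2(X)}=Ce^{-\gamma L}\nu .
\]
By \eqref{comm} and \eqref{cacc} the commutator with the cutoff obeys the same bound, so $\|Hu_L-\iota\beta\|_{\cW_{-\gamma}}\le Ce^{-\gamma L}\nu$. Now $\iota\beta\in H\cZ'$, and $H$ has closed range on $\cV_{-\gamma}$. Therefore $u_L$ lies within distance $Ce^{-\gamma L}\nu$ of an element $\psi\in\cZ'$ with $H\psi=\iota\beta$. This gives
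\begin{equation}\label{inner}
u=\psi_p+u_0+u_2\quad\text{for }\rho<e^L,\qquad b(p)=\beta,\quad u_0\in\cN,
\end{equation}
where
\begin{equation}\label{u2}
\|u_2\|_{H^1(X_0)}+[u_2]_{(T,t_0+1)}\le Ce^{\gamma(t_0-L)}\nu=C\eta\nu .
\end{equation}

\emph{Step 3: matching.} By \eqref{cacc}, \eqref{inner} and \eqref{u2}, $[u_0]_{(t_0-1,t_0)}\preceq e^{\varepsilon L}\nu+|p|$. So Proposition \ref{zero}d) gives
\begin{equation}\label{u0}
[u_0]_{(t_0,\infty)}\preceq e^{\varepsilon L}\nu+|p|,\qquad \|Pu_0\|_{H^1(t_0,\infty)}\preceq\eta(\nu+|p|).
\end{equation}
Also $[\psi_p-P^*p]_I\le Ce^{-\gamma t_0}|p|$. Apply $P$ to \eqref{inner} and compare with \eqref{outer} on $I$. The $H^1(I)$-norm on $\cS$ is equivalent to the fixed norm up to a factor $CL$, so $|p-p_\kappa\alpha|\preceq\eta(\nu+|p|)$. Since $|p_\kappa\alpha|\preceq|\alpha|$, it follows that
\begin{equation}\label{match}
|p|\preceq|\alpha|+\eta\nu,\qquad |\beta-\fD(\kappa)\alpha|\le C|p-p_\kappa\alpha|\preceq\eta\nu .
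\end{equation}

\emph{Step 4: $\alpha$ controls $u$.} The component $u_0$ need not be small, but it drops out of the energy identity. Indeed $Q(u_0,\cdot)=0$ on $\cV_0$, and $\iota\beta$ annihilates $u_0$. Hence $u_1=u-u_0$ satisfies
\begin{equation}\label{energy}
Q(u_1,u_1)+\kappa^2\|u\|^2_{L^2(X)}=\langle\iota\beta,u_1\rangle .
\end{equation}
By Lemma \ref{channels}c),
\[
Q(u_1,u_1)\ge-C\|u_1\|^2_{H^1(X_0)}-C\int_T^\infty|Pu_1|^2dt .
\]
For $t<t_0$ we have $u_1=\psi_p+u_2$, which is bounded by \eqref{u2} and \eqref{match}. For $t>t_0$ we bound $Pu_1$ by \eqref{outer} and \eqref{u0}. As $\Re\kappa^2\ge|\kappa|^2/2$ and $|\beta|\le C|p|$, the real part of \eqref{energy} gives $\nu^2\preceq(|\alpha|+\eta\nu)^2$. For large $L$ this implies $\nu\preceq|\alpha|$. Together with \eqref{match} this is \eqref{hyp}, for any $\delta<\gamma\varepsilon$.
\end{proof}

We can now state the main result.

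\begin{theorem}\label{main}
Assume {\rm(V1)} and {\rm(V2)}, and restrict $H$ to a symmetry class. Let $-s_1^2,\dots,-s_k^2$ be the non-positive eigenvalues of $A$ in this class, and let $U_j=J_\infty\Phi_j$.
\begin{enumerate}[a)]
\item There is a Lagrangian subspace $\Lambda\subset\cS$ such that the set of $\kappa>0$ for which $-\kappa^2$ is an eigenvalue of $H$ is asymptotically equal, with multiplicities, to the corresponding set for $B_\Lambda$. If all $s_j>0$, the latter set is given by \eqref{det}.
\item The number of eigenvalues of $H$ below $E<0$ is
\[
\frac{s_1+\dots+s_k}{2\pi}\,\big|\log|E|\big|+O(1),\qquad E\uparrow0 .
\]
\item For some $\delta>0$, every normalized eigenfunction with eigenvalue $-\kappa^2$ has $L^2$-distance $O(\kappa^\delta)$ from the span of the functions $\rho^{-2}K_{\rmi s_j}(\kappa\rho)U_j(\omega)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $\kappa\in\Sigma_r$ the point $-\kappa^2$ lies outside the essential spectrum of the self-adjoint operator $H$. So $F(\kappa)$ is Fredholm of index zero, and the poles of its inverse are real and simple. Part a) follows from Theorem \ref{fredholm}, Proposition \ref{key} and Lemma \ref{model}. Part b) follows from a) and \eqref{count}, since $H$ is bounded below.

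For c) we keep the notation of the previous proof, with $\kappa>0$ and $\beta=0$. Then $H\psi_p=0$, and $Q(u_1,u_1)=-\nu^2$ by \eqref{energy}. All errors below are $\preceq\eta\nu^2$. First, $Q(u_1,(1-\zeta_{t_0})u_1)=Q(u_2,(1-\zeta_{t_0})u_1)$ is such an error, by \eqref{u2}.

For $t>t_0$ write $u_1=P^*h+g$ with $h=Pu_1$. By \eqref{cacc}--\eqref{match},
\[
\|h-\cK_\kappa\alpha\|_{H^1(t_0,\infty)}\preceq\eta\nu,\qquad [g]_I\preceq\eta\nu,\qquad [g]_{(t_0,\infty)}\preceq e^{\varepsilon L}\nu .
\]
By Lemma \ref{channels}b) the cross terms in $Q(u_1,\zeta_{t_0}u_1)$ are errors. By part c) of that lemma, $\Re Q(g,\zeta_{t_0}g)$ is non-negative up to an error. Since $\cL_\kappa\cK_\kappa\alpha=0$, the remaining term $Q(P^*h,\zeta_{t_0}P^*h)$ equals $-\kappa^2\int\zeta_{t_0}e^{2t}|\cK_\kappa\alpha|^2dt$ up to an error. Consequently
\[
\nu^2\le\sum_jn_j|\alpha_j|^2+CL^C\eta\nu^2 .
\]
Let $k_j=\Psi K_{\rmi s_j}(\kappa\rho)e_j$ for $t>T$, extended by zero. These functions are orthogonal in $L^2(X)$, with $\kappa^2\|k_j\|^2\le n_j$ and $\kappa^2\langle u,k_j\rangle=n_j\alpha_j$. Hence
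\[
\kappa^2\Big\|u-\sum_j\alpha_jk_j\Big\|^2\le\nu^2-\sum_jn_j|\alpha_j|^2\preceq\eta\nu^2 .
\]
Finally \eqref{J2} gives $\|J_te_j-U_j\|_{L^2(S)}\le Ce^{-\delta_0t}$. So $\kappa\|k_j-\rho^{-2}K_{\rmi s_j}(\kappa\rho)U_j\|\preceq\kappa^{\delta_0}$, and c) follows.
\end{proof}

With Proposition \ref{cross} and Example \ref{secular} this yields Efimov's law.

\begin{corollary}\label{cor}
Assume {\rm(V1)} and {\rm(V2)}, and suppose that at least two pairs are resonant.
\begin{enumerate}[a)]
\item Let the masses be equal, and let $E_1\le E_2\le\cdots<0$ be the eigenvalues of $H$, repeated according to multiplicity. There are $C,\delta>0$ such that
\[
E_n=-C\,e^{-2\pi n/s_0}\big(1+O(e^{-\delta n})\big).
\]
In particular $E_n/E_{n+1}\to e^{2\pi/s_0}$. Here $s_0$ is the positive root of \eqref{efimov} if all three pairs are resonant, and of \eqref{efimov} with $4$ in place of $8$ if two are. The same statement holds for three identical bosons.
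\item Let the masses be arbitrary and the potentials radial. If $s^{(\ell)}$ exists and is positive, as is always the case for $\ell=0$, then the negative eigenvalues in angular momentum $\ell$ obey the same formula with $s^{(\ell)}$ in place of $s_0$. Here they are counted without the $(2\ell+1)$-fold degeneracy. For every other $\ell$ there are only finitely many.
\end{enumerate}
\end{corollary}
\begin{proof}
In a) we have $k=1$ in the whole space, and $\vartheta_{ab}=\pi/6$ gives the equations for $s_0$. For identical particles the eigenfunction \eqref{faddeev} has $Y_1=Y_2=Y_3$, so $k=1$ in the bosonic class as well. In b) we fix both angular momentum quantum numbers, and then $k\le1$.
\end{proof}

\begin{rem}
Suppose that two particles of mass $m$ are resonant with a third of mass $m'$, but not with each other, and that the potentials are radial. By \eqref{tau}, $s^{(1)}=0$ exactly when $\tau_1(\vartheta)=1$, where $\sin\vartheta=m/(m+m')$. This is the critical ratio $m/m'\approx13.607$ known for two identical fermions (\cite{Ef2,NE}). The determinant for $\ell=1$ then has a logarithmic principal part, and Corollary \ref{cor} shows that at the critical ratio itself there are only finitely many negative eigenvalues with $\ell=1$.
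\end{rem}

\begin{rem}
The potentials enter the principal part only through the set of resonant pairs and the subspace $\Lambda$, which records the behaviour at infinity of the zero energy solutions. For $k=1$ and $s_1>0$ it is a single phase, the three-body parameter of the physics literature. We have not optimized the exponent $\delta$. In contrast to the conic situation of \cite{MS}, we make no claim about a convergent expansion of the remainder.
\end{rem}

\end{document}
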